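\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=3.2cm,right=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal M(n,D)}
\newcommand{\Mbar}{\overline{\mathcal M}(n,D)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Partial distance data under a lower Ricci bound]
{Reconstruction of manifolds from partial distance data under a lower bound for the Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the determination of a closed Riemannian manifold $M$ from noisy distances between the points of $M$ and the points of a small ball $U\subset M$. Fefferman, Ivanov, Lassas, Lu and Narayanan proved H\"older stability for this problem when the sectional curvature is bounded on both sides and the injectivity radius is bounded from below. We prove H\"older stability in the Gromov--Hausdorff distance assuming only a lower bound for the Ricci curvature and upper bounds for the dimension and the diameter. No lower bound for the volume is needed. It follows that a compact Ricci limit space, collapsed or not, is determined by the restrictions of its distance functions to any non-empty open set. Under the same bounds we obtain H\"older stability for the inverse problem for the heat kernel with sources outside $U$ and observations in $U$.
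\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $D\ge1$. We denote by $\M$ the class of closed connected smooth Riemannian manifolds $M$ such that
\begin{equation}\label{class}
2\le\dim M\le n,\qquad \operatorname{diam}(M)\le D,\qquad \operatorname{Ric}_M\ge-(n-1).
\end{equation}
Its closure in the Gromov--Hausdorff distance $d_{GH}$, with the one-point space left out, is denoted by $\Mbar$. The elements of these closures are the compact Ricci limit spaces. The volume of $M$ can be arbitrarily small, and a limit space can have a lower dimension and a dense singular set.

The measurements are made in an open ball $U=B(y_0,R)$, where $0<R\le1$. A set $Y$ is called an $\e$-net for $V\subset M$ if every point of $V$ is at distance at most $\e$ from a point of $Y$.

Fefferman, Ivanov, Lassas, Lu and Narayanan \cite{FILLN} showed that the distances to the points of $U$, known with error $\e$, determine all distances in $M$ with error $C\e^{1/8}$. Their constant depends on two-sided bounds for the sectional curvature and on the injectivity radius. Our aim is to prove a H\"older estimate under the bounds \eqref{class} alone.

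\subsection{Formulation of the data}
We use the data introduced in \cite{FILLN}. A matrix $[\widehat R_{ij}]$, $1\le i\le I$, $0\le j\le J$, is called \emph{distance data of $M$ with error $\e$} if there is an $\e$-net $\{y_0,\dots,y_J\}$ for $U=B(y_0,R)$ with the following two properties.
\begin{itemize}
\item[(a1)] To each $i$ there corresponds a point $x_i\in M$ with $\max_j|\widehat R_{ij}-d(x_i,y_j)|\le\e$.
\item[(a2)] Each $x\in M$ satisfies $\max_j|\widehat R_{ij}-d(x,y_j)|\le\e$ for at least one $i$.
\end{itemize}
Only the matrix is given. The points $x_i$ and the dimension of $M$ are unknown.

\subsection{Main result}
Objects on a second space $M'$ are marked with a prime.

\begin{theorem}\label{main}
There are $C,\alpha>0$, depending only on $n,D,R$, such that the following holds for $0<\e\le1$. Let $M,M'\in\Mbar$, and suppose that the same matrix is distance data with error $\e$ of both $M$ and $M'$. Then any corresponding points $x_i\in M$ and $x_i'\in M'$ form $C\e^\alpha$-nets for $M$ and $M'$, and
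\[
|d(x_i,x_k)-d'(x_i',x_k')|\le C\e^\alpha\qquad\text{for all }i,k.
\]
In particular, $d_{GH}(M,M')\le C\e^\alpha$.
\end{theorem}

Most of the paper is spent on the following one-sided statement, from which Theorem \ref{main} follows by symmetry.

\begin{theorem}\label{map}
There are $C,\alpha>0$, depending only on $n,D,R$, such that the following holds for $0<\e\le1$. Let $M,M'\in\Mbar$, let $U=B(y_0,R)\subset M$, and let $\Phi:M\to M'$ be any map with
\begin{equation}\label{hyp}
|d'(\Phi x,\Phi y)-d(x,y)|\le\e\qquad\text{for }x\in M,\ y\in U.
\end{equation}
Then $d'(\Phi x,\Phi z)\le d(x,z)+C\e^\alpha$ for all $x,z\in M$.
\end{theorem}

For exact data we obtain uniqueness. To our knowledge this is new even for non-collapsed limit spaces.

\begin{corollary}\label{unique}
Let $M,M'$ be compact Ricci limit spaces, and let $\phi:V\to V'$ be a bijection between non-empty open sets $V\subset M$, $V'\subset M'$. If the sets of functions $\{d(x,\cdot)|_V:x\in M\}$ and $\{d'(x',\phi(\cdot)):x'\in M'\}$ are equal, then $\phi$ extends to an isometry of $M$ onto $M'$.
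\end{corollary}

\begin{remark}
(1) The curvature bound cannot be dropped. If a part of $M$ lies behind a very thin neck, the data record only the distances of its points to the neck. Also, the diffeomorphism type, which is recovered in \cite{FILLN}, is not stably determined in $\M$: the products of a manifold with a small sphere and with a small torus have almost the same data.

(2) No exponent $\alpha$ serves all the classes $\Mbar$. For every $a\ge1/2$ there is a compact Ricci limit space with an isometric circle action whose metric near a singular circle $\{r=0\}$ is $dr^2+r^{-4a}dv^2$, see \cite{PW} and \cite{DHPW}. Two points of this circle that differ by $\e$ in $v$ are at distance $c\,\e^{1/(1+2a)}$. By the circle symmetry, their distance functions differ by $O(\e)$ on a ball in the regular part.

(3) Any element of $\M$ that fits the data is an approximate reconstruction of $M$. Unlike \cite{FILLN}, we do not give an algorithm for finding one, and our exponent is much smaller than $1/8$.
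\end{remark}

\section{The inverse problem for the heat kernel and related results}

\subsection{Noisy heat kernel with separated sources and observations}
Let $p_t(x,y)$ be the heat kernel of $M$ with respect to the normalized volume measure.

\begin{theorem}\label{heat}
Let $M,M'\in\M$, $0<\sigma\le1$ and $0<h\le\sigma^{1/2}$. Let $\{y_j\}$ and $\{z_i\}$ be finite $h$-nets for $U=B(y_0,R)$ and for $M\setminus\overline U$, and let $\{y_j'\}$, $\{z_i'\}$ be such nets in $M'$. Suppose that $|d(y_j,y_k)-d'(y_j',y_k')|\le h$ for all $j,k$, and that for one time $t\in(0,\sigma]$,
\begin{equation}\label{noise}
e^{-\sigma/t}\le\frac{p'_t(y_j',z_i')}{p_t(y_j,z_i)}\le e^{\sigma/t}\qquad\text{for all }i,j.
\end{equation}
Then $d_{GH}(M,M')\le C\sigma^{\alpha/3}$, where $C=C(n,D,R)$ and $\alpha$ is as in Theorem \ref{main}.
\end{theorem}

The corresponding theorem in \cite{FILLN} assumes bounded geometry and $\operatorname{Ric}\ge0$. There \eqref{noise} is imposed on the unnormalized kernels for all $t\in(0,1)$. This implies our hypothesis with $2\sigma$ in place of $\sigma$, since the ratio of the volumes is absorbed when $t$ is small.

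\subsection{Earlier results and a priori bounds}
Recovering a manifold from its distance functions is the geometric step of the boundary control method. For uniqueness on smooth manifolds see \cite{KKL} and \cite{HLOS}. Stability was proved by Katsuda, Kurylev and Lassas \cite{KaKL} for boundary distances, by Ivanov \cite{Iv} for distance differences, and with explicit constants in \cite{FILLN}, which is the closest work to ours. All three assume bounds for the sectional curvature and the injectivity radius. The method of \cite{FILLN} was applied to orbifolds in \cite{LLY}. Lipschitz stability holds for length spaces on which the map from points to distance functions is a locally isometric embedding \cite{IKLSS}. This condition typically fails when $U$ is a small ball.

Honda and Lu \cite{HL} ask whether the heat kernel on $U\times U$ determines $M$ stably under the bounds \eqref{class}. They prove this, without a rate, when the Ricci curvature is bounded on both sides and the volume is bounded from below. Their uniqueness theorem requires an open subset of full measure carrying a Lipschitz Riemannian metric. Theorem \ref{heat} settles the variant of their question in which the sources fill $M\setminus\overline U$. We do not treat data on $U\times U$. Some condition on the sources is necessary, since Ylinen \cite{Yl} found non-isometric manifolds with the same spectral kernels, and hence the same heat kernels, between two disjoint open sets.

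\subsection{The method}
The outline comes from \cite{FILLN}. One identifies the geodesics issuing from $U$, reads off the inner products of their directions from the first variation of distances, and shows that there are enough such directions. Under \eqref{class} each step needs a different proof. Toponogov's theorem is not available. In a collapsed manifold the directions to $U$ are nearly orthogonal to the collapsed fibres, so they do not contain a uniform frame. Moreover, the volume measures of $M$ and $M'$ are not known to be comparable, so that a set which is negligible in one space may be large in the other.

We therefore use on $M'$ only estimates that hold along every minimizing geodesic. The frame is replaced by Proposition \ref{span}: on a large part of $M$, the gradient of any squared distance function is close in $L^1$ to a combination of directions to $U$ with controlled coefficients. This rests on a volume bound for sets whose points cannot be told apart from $U$. The bound is expressed through the entropy of the heat kernel, which adapts to the dimension seen at each scale.

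Several ideas are borrowed. Smoothing distance functions by the heat flow, the excess estimate \eqref{excess} and the comparability of small balls along a geodesic, of which \eqref{osc} is a form, go back to Colding and Naber \cite{CN}. Commutator estimates for transport equations are due to DiPerna and Lions \cite{DL} and, with the heat flow as mollifier, to Ambrosio and Trevisan \cite{AT}. The dual use of the gradient estimate is in the spirit of Kuwada \cite{Ku}. The dependence of the entropy on its base point is central in Bamler's work \cite{Ba}. Lemma \ref{branch} without a rate follows from Deng's non-branching theorem \cite{De}.

Section \ref{prel} collects standard estimates. Section \ref{var} contains the first variation formula that we use. Section \ref{geod} transfers geodesics from $M$ to $M'$, and Section \ref{frame} studies the directions to the measurement points. The two metrics are compared locally in Section \ref{local} and globally in Section \ref{global}. Theorem \ref{heat} is proved in Section \ref{heatsec}.

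\section{Preliminaries}\label{prel}

\subsection{Notation}
Until the end of Section \ref{local}, all spaces belong to $\M$. The letters $C,c$ denote positive constants depending only on $n,D,R$, and ``small'' means smaller than such a constant. We write $m$ for the volume measure normalized by $m(M)=1$, $\|\cdot\|_p$ for the norm of $L^p(m)$, $P_t=e^{t\Delta}$, and $L_t=\log(2/t)$. Times lie in $(0,1]$ unless stated otherwise. Put
\[
r_y=d(y,\cdot),\qquad \rho_y=\tfrac12r_y^2,\qquad \Gamma_yh=\ip{\nabla\rho_y}{\nabla h}.
\]
Geodesics are minimizing, possibly constant, and have constant speed on $[0,1]$. If $\gamma(0)=y$ and $\tau<1$, then $\nabla\rho_y(\gamma(\tau))=\tau\dot\gamma(\tau)$. Thus $\Gamma_y$ acts along $\gamma$ as $\tau\,d/d\tau$. The geodesic from $y$ to $x$, which is unique for almost every $x$, is $\gamma_{y,x}$.

\subsection{Consequences of the Ricci bound}
The volume and Laplacian comparison theorems \cite{Cha} give, for $r,\tau\in(0,1]$ and $F\ge0$,
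\begin{gather}
m(B(x,2r))\le Cm(B(x,r)),\qquad m(B(x,r))\ge cr^n,\label{BG}\\
\Delta r_y\le C/r_y,\qquad \Delta\rho_y\le C\quad\text{as distributions},\label{lap}\\
\int F(\gamma_{y,x}(\tau))\,dm(x)\le C\tau^{-n}\|F\|_1.\label{MCP}
\end{gather}
The measure $\Delta\rho_y$ has total mass zero, so its total variation is at most $C$.

A \emph{ray} from $y$ is a geodesic from $y$ to a cut point. Polar coordinates give a probability measure $\pi_y$ on the rays and probability densities $A_\gamma$ on $[0,1]$ such that
\begin{equation}\label{polar}
\int F\,dm=\int\!\!\int_0^1F(\gamma(\tau))A_\gamma(\tau)\,d\tau\,d\pi_y(\gamma),\qquad
A_\gamma\le C,\qquad \operatorname{Var}(\tau A_\gamma)\le C.
\end{equation}
Here $\operatorname{Var}$ is the total variation. The two bounds are checked in Lemma \ref{jac}.

We use the following facts on the heat flow. The first line consists of the Bakry--\'Emery estimate and the reverse Poincar\'e inequality \cite{BGL}. The next two follow from the Gaussian bounds and the gradient estimate of Li and Yau \cite{LY}. The fourth is Wang's log-Harnack inequality \cite{Wa}, applied to $p_t(z,\cdot)/p_t(x,\cdot)$. The last is the integrated maximum principle \cite[Ch.~12]{Gr}, valid for all $t>0$.
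\begin{gather}
|\nabla P_th|^2\le e^{2(n-1)t}P_t|\nabla h|^2,\qquad |\nabla P_th|^2\le Ct^{-1}P_t(h^2),\label{BE}\\
ce^{-Cd(x,z)^2/t}\le m(B(x,\sqrt t))\,p_t(x,z)\le Ce^{-cd(x,z)^2/t},\label{gauss}\\
\int d(x,z)^2p_t(x,z)\,dm(z)\le Ct,\qquad \int|\nabla_z\log p_t(x,z)|^2p_t(x,z)\,dm(z)\le\frac Ct,\label{moments}\\
\int p_t(z,\cdot)\log\frac{p_t(z,\cdot)}{p_t(x,\cdot)}\,dm\le\frac{d(x,z)^2}{4t}+C,\label{wang}\\
\int(P_t1_Q)^2\,e^{d(\cdot,Q)^2/2t}\,dm\le m(Q)\qquad\text{for open }Q\subset M.\label{DG}
\end{gather}

The entropy of the heat kernel is $H_t(x)=\int p_t(x,\cdot)\log p_t(x,\cdot)\,dm$. It is smooth, and by Jensen's inequality, \eqref{gauss} and \eqref{moments},
\begin{equation}\label{Hvol}
H_t\ge0,\qquad |H_t(x)+\log m(B(x,\sqrt t))|\le C.
\end{equation}
We fix a median $E(t)$ of $H_t$ with respect to $m$.

\begin{lemma}\label{lower}
If $z$ is a midpoint of $x$ and $y$, then $\log p_{2t}(x,y)\ge H_t(z)-d(x,y)^2/8t-C$.
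\end{lemma}

\begin{proof}
By the semigroup property and Jensen's inequality,
\[
\log p_{2t}(x,y)\ge\int p_t(z,\cdot)\log\frac{p_t(x,\cdot)\,p_t(y,\cdot)}{p_t(z,\cdot)}\,dm .
\]
Apply \eqref{wang} to the pairs $(x,z)$ and $(y,z)$.
\end{proof}

\section{First variation for the heat flow}\label{var}

We first show that differentiation along a geodesic almost commutes with $P_t$. We write $[\Gamma_y,P_t]=\Gamma_yP_t-P_t\Gamma_y$.

\begin{lemma}\label{comm}
For each $y$ and $t$ there is a continuous function $\omega\ge0$ on the complement of the cut locus of $y$ such that
\begin{equation}\label{pointcomm}
|[\Gamma_y,P_t]h|\le\omega\,(P_t|\nabla h|^2)^{1/2}
\end{equation}
there, for all Lipschitz functions $h$. On every geodesic $\gamma$ from $y$, and for $0<\delta\le1/4$,
\begin{gather}
\int_\delta^{1-\delta}\omega(\gamma(\tau))\frac{d\tau}\tau\le C\sqrt t\,\log\frac1\delta,\qquad
\int_0^1\omega(\gamma(\tau))\,d\tau\le C\sqrt t\,L_t,\label{omega}\\
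\int_0^1|\rho_y-P_t\rho_y|(\gamma(\tau))\,d\tau\le CtL_t.\label{rhoL1}
\end{gather}
\end{lemma}

\begin{proof}
Fix $x$ outside the cut locus. Consider the Hilbert space of vector fields that are square integrable for $p_t(x,\cdot)m$. By \eqref{BE}, the functional $\nabla h\mapsto\Gamma_yP_th(x)$ is represented by a field $v$ of norm at most $e^{(n-1)t}|\nabla\rho_y(x)|$. Then $[\Gamma_y,P_t]h(x)$ is the inner product of $v-\nabla\rho_y$ with $\nabla h$. Expanding the square of the norm of $v-\nabla\rho_y$, we obtain \eqref{pointcomm} with
\[
\omega^2=e^{2(n-1)t}|\nabla\rho_y|^2-2\Gamma_yP_t\rho_y+P_t|\nabla\rho_y|^2\le C .
\]

Let $b(\tau)=(\rho_y-P_t\rho_y)(\gamma(\tau))$, and define $\tilde b$ in the same way with $\rho_{\gamma(1)}$ in place of $\rho_y$. Both are at least $-Ct$ by \eqref{lap}. The function $\rho_y/\tau+\rho_{\gamma(1)}/(1-\tau)$ attains its minimum over $M$ at $\gamma(\tau)$. Hence $b/\tau+\tilde b/(1-\tau)\le0$, and
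\begin{equation}\label{excess}
-Ct\le b(\tau)\le Ct/(1-\tau).
\end{equation}
Since also $|b|\le C\sqrt t$ by \eqref{moments}, this gives \eqref{rhoL1}.

As $|\nabla\rho_y|^2=2\rho_y$, on $\gamma$ we have $\omega^2=2(e^{2(n-1)t}-1)\rho_y+2\tau\dot b-2b$. Therefore
\[
\int_0^s\omega^2\,d\tau\le Cts+2sb(s)-4\int_0^sb\,d\tau\le\frac{Cts}{1-s}.
\]
By the Cauchy--Schwarz inequality, the integral of $\omega/\tau$ over $[s,2s]$ or over $[1-2s,1-s]$ is at most $C\sqrt t$ when $s\le1/4$. Summing over dyadic $s$ gives the first bound in \eqref{omega}. The second follows by taking $\delta=\sqrt t/4$.
\end{proof}

Integrating over the rays from $y$ by \eqref{polar}, we get
\begin{equation}\label{commL1}
\|\omega\|_1\le C\sqrt t\,L_t,\qquad \|[\Gamma_y,P_t]h\|_1\le C\sqrt t\,L_t\operatorname{Lip}(h).
\end{equation}

\begin{lemma}\label{gram}
For all $y,w\in M$, the function $h=\ip{\nabla\rho_y}{\nabla\rho_w}$ satisfies
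\[
\|h-P_th\|_1\le Ct^{1/4},\qquad \iint|h(x)-h(z)|\,p_t(x,z)\,dm\,dm\le Ct^{1/8}.
\]
\end{lemma}

\begin{proof}
The function $\rho_w-P_t\rho_w$ is bounded by $C\sqrt t$, and its Laplacian has total variation at most $C$. Hence $\|\nabla(\rho_w-P_t\rho_w)\|_2^2\le C\sqrt t$. Since $h-P_th=\Gamma_y(\rho_w-P_t\rho_w)+[\Gamma_y,P_t]\rho_w$, the first bound follows from \eqref{commL1}. For the second, use $\iint|h(x)-h(z)|^2p_t=2\int h(h-P_th)$.
\end{proof}

Next we apply Lemma \ref{comm} to the entropy. It is essential that the last two bounds below do not depend on $t$.

\begin{proposition}\label{entropy}
We have $\|\Gamma_yH_t\|_1\le CL_t$ for all $y$. There is a constant $C_1$ such that for every geodesic $\gamma$ and $0<\delta\le1/4$,
\begin{gather}
|H_t(\gamma(\tau_1))-H_t(\gamma(\tau_2))|\le C_1\log(1/\delta)\qquad\text{for }\tau_1,\tau_2\in[\delta,1-\delta],\label{osc}\\
m\big(\{|H_t-E(t)|>C_1\log(1/\delta)\}\big)\le C\delta.\label{conc}
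\end{gather}
\end{proposition}

\begin{proof}
Fix $x$ and let $h=\log p_t(x,\cdot)$. Then $\nabla H_t(x)=\nabla P_th(x)$, and integration by parts gives $P_t\Gamma_yh(x)=-P_t\Delta\rho_y(x)$. By \eqref{pointcomm} and \eqref{moments},
\[
|\Gamma_yH_t+P_t\Delta\rho_y|\le C\omega/\sqrt t .
\]
With \eqref{commL1} this proves the first claim. With \eqref{lap} it gives $\tau\frac d{d\tau}H_t(\gamma(\tau))\ge-C-C\omega/\sqrt t$ for $y=\gamma(0)$. By \eqref{omega}, $H_t\circ\gamma$ decreases by at most $C\log(1/\delta)$ over any subinterval of $[\delta,1-\delta]$. Reversing $\gamma$, we obtain \eqref{osc}.

Fix $y$. By \eqref{polar}, all $x$ outside a set of measure $C\delta$ have the form $\gamma(\tau)$, with $\gamma$ a ray from $y$ and $2\delta\le\tau\le1-\delta$. For such $x$, the values of $H_t$ at $x$ and at the unique midpoint of $x,y$ differ by at most $C\log(1/\delta)$. The same holds with $x$ and $y$ exchanged. Thus $|H_t(x)-H_t(y)|\le C\log(1/\delta)$ outside a set of $m\otimes m$-measure $C\delta$. As $E(t)$ is a median, \eqref{conc} follows.
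\end{proof}

\section{Finding geodesics issuing from the measurement domain}\label{geod}

Two almost minimizing paths with a common initial part cannot separate. We need this fact with a power rate, and derive it from \eqref{lap} by a weighted integral estimate.

\begin{lemma}\label{branch}
There is $\alpha_0\in(0,1)$, depending only on $n,D$, with the following property. If $\e>0$ and $d(p,z)+d(z,x_i)\le d(p,x_i)+\e$ for $i=1,2$, then
\[
\min\big\{d(p,z),\ d(x_1,x_2)-|d(p,x_1)-d(p,x_2)|\big\}\le C\e^{\alpha_0}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Reduction.} Let $d(p,x_1)\le d(p,x_2)$. If $d(p,z)>d(p,x_1)$, then $d(z,x_1)\le\e$ and the second term in the minimum is at most $2\e$. Otherwise a geodesic from $z$ to $x_2$ contains a point $\tilde x$ with $d(p,\tilde x)=d(p,x_1)$. This point satisfies the hypothesis, and $d(\tilde x,x_2)\le d(p,x_2)-d(p,x_1)+\e$. We may thus assume that $d(p,x_1)=d(p,x_2)=\ell$. We may also assume that $\e\le1$ and that $s=d(x_1,x_2)$ and $\delta=d(p,z)$ are at least $20\e$.

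\emph{Step 2: The weights.} Put $r=r_p$, $u_i=r_{x_i}$, $w=u_1+u_2\ge s$, and
\begin{gather*}
e_i=r+u_i-\ell\ge0,\qquad f_1=2e_1+e_2+\e,\qquad f_2=e_1+2e_2+\e,\\
S=|\nabla e_1|^2+|\nabla e_2|^2,\qquad k=\frac1r+\frac2w,\qquad \psi=\Big(\frac rw\Big)^K,\qquad \Omega=\{Kkf_1\le\theta\}.
\end{gather*}
The numbers $\theta\le1$ and $K\ge n+2$ are chosen below, and until then $C,c$ do not depend on them. We have $\frac12\le f_1/f_2\le2$ and, almost everywhere,
\[
|\nabla f_1|^2+|\nabla f_2|^2\ge S,\qquad \ip{\nabla r}{\nabla e_i}=\tfrac12|\nabla e_i|^2,\qquad
\nabla\log\psi=K\Big(k\nabla r-\frac{\nabla e_1+\nabla e_2}w\Big).
\]
Consequently, on $\Omega$,
\begin{equation}\label{psi}
|\ip{\nabla\log\psi}{\nabla e_i}|\le C\theta S/f_1,\qquad \ip{\nabla\log\psi}{\nabla r}\ge Kk-C\theta S/f_1.
\end{equation}
Let $0\le\zeta\le1$ be $8/s$-Lipschitz, equal to $0$ on the balls $B(x_i,s/8)$ and to $1$ outside the balls $B(x_i,s/4)$. Set $\varphi_j=\zeta\psi f_j^{-n-1}$.

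On $\Omega$ we have $|u_1-u_2|\le f_1\le w/2$. Hence $u_i\ge w/4$, so that $\zeta=1$ and $1/u_i\le2k$ there. Outside $\Omega$ we have $1/f_j\le2Kk/\theta$, and therefore
\begin{equation}\label{outside}
|\nabla\varphi_j|+\varphi_j\Big(k+\frac1{u_1}+\frac1{u_2}\Big)\le C_{K,\theta}\,s^{-1}\psi k^{n+2}\le C_{K,\theta}'\,s^{-K-n-3}=:\mathcal E .
\end{equation}

\emph{Step 3: Two integral inequalities.} By \eqref{lap},
\[
-\int\ip{\nabla\varphi_j}{\nabla f_j}\,dm\le C\int\varphi_j\Big(\frac1r+\frac1{u_1}+\frac1{u_2}\Big)dm .
\]
On $\Omega$, \eqref{psi} gives $-\sum_j\ip{\nabla\varphi_j}{\nabla f_j}\ge(c-C\theta)\varphi_1S/f_1$. Fixing $\theta$ small, we get
\begin{equation}\label{cacc}
\int_\Omega\varphi_1\frac S{f_1}\,dm\le C\int_\Omega\varphi_1k\,dm+C\mathcal E .
\end{equation}
Next, $-\int\ip{\nabla\varphi_1}{\nabla u_1}\,dm\le C\int\varphi_1/u_1\,dm$. Since $-\nabla u_1=\nabla r-\nabla e_1$, on $\Omega$ we have $-\ip{\nabla\varphi_1}{\nabla u_1}\ge\varphi_1(Kk-CS/f_1)$. Together with \eqref{cacc} this yields
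\[
K\int_\Omega\varphi_1k\,dm\le C\int_\Omega\varphi_1k\,dm+C\mathcal E .
\]
We fix $K\ge 2C$ and use \eqref{outside} to obtain $\int_M\varphi_1k\,dm\le Cs^{-K-n-3}$.

On $B(z,\e)$ we have $f_1\le10\e\le s/2$, hence $\zeta=1$, and $r\ge\delta/2$. By \eqref{BG} the last integral is at least $c\delta^K\e^{-n-1}\e^n$. Thus $\delta^Ks^{K+n+3}\le C\e$, and we take $\alpha_0=1/(2K+n+3)$.
\end{proof}

From now on $\beta=\alpha_0^2$ and $U_0=B(y_0,R/2)$.

\begin{proposition}\label{shadow}
Let $\Phi$ satisfy \eqref{hyp} with $\e$ small.
\begin{itemize}
\item[(1)] $d'(\Phi x,\Phi z)\le C(d(x,z)+\e)^\beta$ for all $x,z\in M$.
\item[(2)] For every geodesic $\gamma$ from a point $y\in U_0$ there is a geodesic $\gamma'$ from $\Phi y$ with $d'(\gamma'(\tau),\Phi\gamma(\tau))\le C\e^\beta$ for all $\tau\in[0,1]$. We call $\gamma'$ a shadow of $\gamma$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) We may assume that $x\notin U$ and that $d(x,z)$ is small. Let $y_1$ lie on a geodesic from $y_0$ to $x$, at distance $R/2$ from $y_0$. The points $\Phi y_0,\Phi y_1,\Phi x,\Phi z$ satisfy the hypothesis of Lemma \ref{branch} with error $2d(x,z)+3\e$. Since $d'(\Phi y_0,\Phi y_1)\ge R/4$, the lemma bounds the second term in the minimum. This proves (1).

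(2) Let $\ell$ be the length of $\gamma$, and put $\xi(s)=\Phi\gamma(s/\ell)$; the case $\ell=0$ is trivial. We claim that
\[
\big|d'(\xi(s_1),\xi(s_2))-|s_1-s_2|\big|\le\eta:=C\e^{\alpha_0}.
\]
If $\min(s_1,s_2)\le R/4$, this follows from \eqref{hyp}. Otherwise use $|d'(\xi(0),\xi(s_i))-s_i|\le\e$, together with the triangle inequality for the lower bound and Lemma \ref{branch}, with $p=\xi(0)$ and $z=\xi(R/4)$, for the upper bound.

Let $h=C_2\eta^{\alpha_0}$ with a large constant $C_2$. If $\ell\le h$, take $\gamma'$ constant. Otherwise let $\gamma'$ be a geodesic from $\xi(0)$ to $z=\xi(\ell-h)$. Put $p=\xi(\ell)$, $s=\tau(\ell-h)$, $x_1=\gamma'(\tau)$ and $x_2=\xi(s)$. For $i=1,2$ we have $d'(\xi(0),x_i)\le s+\eta$ and $d'(z,x_i)\le\ell-h-s+\eta$, so
\[
\ell-s-2\eta\le d'(p,x_i)\le d'(p,z)+d'(z,x_i)\le\ell-s+2\eta .
\]
As $d'(p,z)\ge h-\eta$ and $C_2$ is large, Lemma \ref{branch} gives $d'(x_1,x_2)\le C\eta^{\alpha_0}$. Finally, $d'(x_2,\Phi\gamma(\tau))\le h+\eta$.
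\end{proof}

\section{The span of the directions to the measurement points}\label{frame}

This section concerns $M$ only. Let $\nu=m|_{U_0}/m(U_0)$. For $\xi\in T_xM$ and a piecewise smooth curve $\mu$, define
\[
N(\xi)=\int|\ip{\nabla\rho_y(x)}\xi|\,d\nu(y),\qquad \mathcal L(\mu)=\int N(\dot\mu)=\int\operatorname{Var}(\rho_y\circ\mu)\,d\nu(y).
\]
Cut loci are null sets, so $N$ is continuous on $TM$ by dominated convergence, and the last equality holds by Fubini's theorem. One may think of $\mathcal L$ as the length seen from $U_0$.

\begin{lemma}\label{volume}
If $0<T\le1/2$ and $\mathcal L(\mu)\le T$, then the open $T$-neighborhood $Q$ of $\mu$ satisfies $m(Q)\le Ce^{-2E(T)}$.
\end{lemma}

If $M$ looks $k$-dimensional at the scales between $T$ and $1$, the right side is comparable to $T^k$, which is the measure of a single ball of radius $T$.

\begin{proof}
The set $B=\{y\in U_0:\operatorname{Var}(\rho_y\circ\mu)\le2T\}$ has $m(B)\ge m(U_0)/2\ge c$. For $x\in Q$ and $y\in B$ we have $d(x,y)^2\le d(y,Q)^2+CT$.

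Fix $x\in Q$. By \eqref{MCP} and \eqref{conc} with a small constant $\delta$, the inequality $H_T(\gamma_{x,y}(1/2))\ge E(T)-C$ holds for all $y$ outside a set of measure $m(U_0)/4$. For the remaining $y\in B$, Lemma \ref{lower} gives $p_{2T}(x,y)\,e^{d(y,Q)^2/8T}\ge ce^{E(T)}$. We integrate in $y$ and then in $x\in Q$. By the Cauchy--Schwarz inequality and \eqref{DG},
\[
ce^{E(T)}m(Q)\le\int P_{2T}1_Q\;e^{d(\cdot,Q)^2/8T}\,dm\le m(Q)^{1/2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{span}
There is a constant $C_3\ge1$ such that the following holds. Let $0<T\le1/2$, $\lambda\ge0$, and
\[
G=\{H_{T^2}\le E(T^2)+\lambda\},\qquad \Lambda=C_3\max\big\{1,\ e^{\lambda+E(T^2)-2E(T)}\big\}.
\]
For every $q\in M$ there is a measurable function $a:M\times U_0\to[-\Lambda,\Lambda]$ such that
\[
X(x):=\nabla\rho_q(x)-\int a(x,y)\nabla\rho_y(x)\,d\nu(y)\qquad\text{satisfies}\qquad\int_G|X|\,dm\le C\Lambda T^{1/16}.
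\]
\end{proposition}

\begin{proof}
\emph{Step 1: A function close to $\rho_q$ whose gradient lies in the span.} Let $G_+=\{H_{T^2}<E(T^2)+\lambda+2\}$. By \eqref{Hvol}, a ball of radius $T$ centered in $G_+$ has measure at least $ce^{-E(T^2)-\lambda}$. A curve whose endpoints are at distance $\ell$ contains the centers of at least $\ell/2T$ disjoint balls of radius $T$. If the curve lies in $G_+$ and has $\mathcal L\le T$, Lemma \ref{volume} therefore gives $\ell\le\Lambda T/D$, provided that $C_3$ is large. Cutting an arbitrary curve $\mu:[0,1]\to G_+$ into such pieces, we find
\[
|\rho_q(\mu(1))-\rho_q(\mu(0))|\le\Lambda(\mathcal L(\mu)+T).
\]
For $x\in G_+$ let $u(x)$ be the infimum of $\rho_q(\mu(0))+\Lambda\mathcal L(\mu)$ over the curves in $G_+$ ending at $x$. Then $v=\rho_q-u$ satisfies $0\le v\le\Lambda T$.

The function $u$ is locally Lipschitz, and $|du(\xi)|\le\Lambda N(\xi)$ wherever it is differentiable. For bounded measurable vector fields $Z$, consider the functions $(x,y)\mapsto\ip{Z}{\nabla\rho_y}(x)$ in $L^1(G_+\times U_0,m\otimes\nu)$. On this subspace, $\int_{G_+}\ip Z{\nabla u}\,dm$ is a well-defined functional of norm at most $\Lambda$. By the Hahn--Banach theorem there is a measurable $a_0$ with $|a_0|\le\Lambda$ and
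\[
\nabla u(x)=\int a_0(x,y)\nabla\rho_y(x)\,d\nu(y)\qquad\text{for almost every }x\in G_+.
\]

\emph{Step 2: The gradient of $v$ has small averages.} Let $\chi=\chi_0(H_{T^2}-E(T^2)-\lambda)$, where $\chi_0:\mathbb R\to[0,1]$ is a fixed smooth function, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Then $\chi=1$ on $G$, the support of $\chi$ is compact in $G_+$, and $\|\Gamma_w\chi\|_1\le CL_T$ for every $w\in M$ by Proposition \ref{entropy}. If $|\psi|\le1$ and $\varphi=P_T\psi$, integration by parts and \eqref{BE} give
\[
\Big|\int\varphi\chi\,\Gamma_wv\,dm\Big|\le\Lambda T\big(\|\Gamma_w\varphi\|_1+\|\Gamma_w\chi\|_1+C\big)\le C\Lambda T^{1/2}.
\]
Hence $\|P_T(\chi\Gamma_wv)\|_1\le C\Lambda T^{1/2}$.

\emph{Step 3: Averaging the coefficients.} Since $m(G)\ge1/2$, we have $P_T\chi>0$. Define $a(\cdot,y)=P_T(\chi a_0(\cdot,y))/P_T\chi$. Then $|a|\le\Lambda$ and
\[
P_T\chi(x)\ip X{\nabla\rho_w}(x)=\int p_T(x,z)\chi(z)\Big[\Gamma_w\rho_q(x)-\int a_0(z,y)\,\Gamma_w\rho_y(x)\,d\nu(y)\Big]dm(z).
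\]
If $x$ is replaced by $z$ inside the brackets, the right side becomes $P_T(\chi\Gamma_wv)(x)$. By Lemma \ref{gram} this replacement costs at most $C\Lambda T^{1/8}$ in $L^1$. Thus
\[
\int P_T\chi\,|\ip X{\nabla\rho_w}|\,dm\le C\Lambda T^{1/8}\qquad\text{for all }w\in M.
\]
Since $|X|^2\le|\ip X{\nabla\rho_q}|+\Lambda\int|\ip X{\nabla\rho_w}|\,d\nu(w)$, it follows that $\int|X|^2P_T\chi\,dm\le C\Lambda^2T^{1/8}$. By Lemma \ref{ratio}, $\int\chi^2/P_T\chi\,dm\le C$. The Cauchy--Schwarz inequality now gives $\int\chi|X|\,dm\le C\Lambda T^{1/16}$.
\end{proof}

The proposition is useful at scales where $E(T^2)-2E(T)$ is not too large. Such scales always exist.

\begin{lemma}\label{scale}
Let $0<\kappa<1$, $l=\lceil2n/\kappa\rceil$, and let $T_0$ be small. There is $T\in[T_0^{2^l},T_0]$ with $E(T^2)-2E(T)\le\kappa\log(1/T)$.
\end{lemma}

\begin{proof}
Put $T_i=T_0^{2^i}$ and $s_i=E(T_i)/\log(1/T_i)$. By \eqref{Hvol} and \eqref{BG}, $0\le s_i\le n$. Hence $s_{i+1}-s_i\le\kappa/2$ for some $i<l$. Take $T=T_i$.
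\end{proof}

\section{Local comparison of the two metrics}\label{local}

In this section $\Phi$ is a Borel map satisfying \eqref{hyp} with $\e$ small. We use three time scales,
\begin{equation}\label{scales}
\e^\beta\le T\le\tfrac12,\qquad t=T^{1/16},\qquad\sigma=t^{\beta/2},
\end{equation}
so that $\e^\beta\le t\le\sigma$. For $y\in U_0$ let $\rho'_y=\frac12d'(\Phi y,\cdot)^2$. For a Lipschitz function $g$ on $M'$, define a function on $M$ by
\[
b_y[g]=\big(P'_\sigma\ip{\nabla\rho_y'}{\nabla g}\big)\circ\Phi .
\]
For fixed $x$, the number $b_y[g](x)$ is the inner product of $\nabla\rho_y'$ and $\nabla g$ in the Hilbert space of vector fields on $M'$ with weight $p'_\sigma(\Phi x,\cdot)$. We show that these inner products agree with inner products in $T_xM$.

\begin{lemma}\label{angles}
For all $y,w\in U_0$, $\ \|b_y[\rho_w']-\ip{\nabla\rho_y}{\nabla\rho_w}\|_1\le Ct^{\beta/10}$.
\end{lemma}

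\begin{proof}
Let $B=b_y[\rho'_w]-P_\sigma\Gamma_y\rho_w$ and $Z=(P'_\sigma\rho_w')\circ\Phi-P_\sigma\rho_w$. We have $|\rho_w'\circ\Phi-\rho_w|\le C\e$, so $|Z|\le C\sqrt\sigma$. Applying \eqref{rhoL1} to the rays from $w$ and to their shadows, and using \eqref{polar}, we obtain
\begin{equation}\label{Z}
\|Z\|_1\le C\sigma L_\sigma .
\end{equation}

Now let $\gamma$ be a ray from $y$ with shadow $\gamma'$. Let $B_\gamma(\tau)$ and $Z_\gamma(\tau)$ be the smooth functions obtained from $B(\gamma(\tau))$ and $Z(\gamma(\tau))$ by replacing $\Phi\gamma(\tau)$ with $\gamma'(\tau)$. By \eqref{BE} and Proposition \ref{shadow}(2),
\[
|B_\gamma-B\circ\gamma|\le C\sqrt\sigma,\qquad|Z_\gamma-Z\circ\gamma|\le C\sigma,\qquad|B_\gamma|\le C,\qquad|\dot B_\gamma|\le C/\sqrt\sigma .
\]
Lemma \ref{comm}, used on $\gamma$ and on $\gamma'$, gives $\int_0^1|B_\gamma-\tau\dot Z_\gamma|\,d\tau\le C\sqrt\sigma L_\sigma$. Integrating by parts and using the bounds in \eqref{polar}, we find
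\[
\int_0^1B_\gamma^2A_\gamma\,d\tau\le C\sqrt\sigma L_\sigma+\int_0^1B_\gamma\,\tau A_\gamma\,\dot Z_\gamma\,d\tau
\le C\sqrt\sigma L_\sigma+\frac C{\sqrt\sigma}\int_0^1|Z_\gamma|A_\gamma\,d\tau .
\]
The resulting inequality remains true with $B\circ\gamma$ and $Z\circ\gamma$ in place of $B_\gamma$ and $Z_\gamma$. Integration over $\gamma$ and \eqref{Z} give $\|B\|_2^2\le C\sqrt\sigma L_\sigma$. Thus $\|B\|_1\le C\sigma^{1/5}$, and Lemma \ref{gram} completes the proof.
\end{proof}

The next lemma compensates for the fact that $\Phi$ is so far only known to be H\"older continuous, up to a small error.

\begin{lemma}\label{pull}
Let $g$ be $1$-Lipschitz on $M'$. There is a smooth function $F$ on $M$ such that
\[
|F-g\circ\Phi|\le Ct^{\beta/4},\qquad|\nabla F|\le Ct^{-1/2},\qquad\|\Gamma_yF-b_y[g]\|_1\le Ct^{\beta/5}\quad\text{for all }y\in U_0.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{shadow}(1), the function $f_0=(P'_\sigma g)\circ\Phi$ satisfies $|f_0(x)-f_0(z)|\le C_4(d(x,z)+\e)^\beta$. Put
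\[
f(x)=\inf_z\big(f_0(z)+C_4(d(x,z)+\e)^\beta\big),\qquad F=P_tf .
\]
The function $f$ is Lipschitz, with a constant that depends on $\e$. Moreover $|f(x)-f(z)|\le C_4d(x,z)^\beta$ and $|f-f_0|\le Ct$. By \eqref{moments}, $|F-g\circ\Phi|\le C(t^{\beta/2}+\sqrt\sigma)\le Ct^{\beta/4}$. The second inequality in \eqref{BE}, applied at $x$ to $f-f(x)$, gives $|\nabla P_sf|\le Cs^{(\beta-1)/2}$ for all $s\le 1$. It remains to estimate the three terms in
\[
\Gamma_yF-b=[\Gamma_y,P_t]f+P_t(\Gamma_yf-b)+(P_tb-b),\qquad b=b_y[g].
\]

For the first term, the identity $[\Gamma_y,P_{2s}]f=[\Gamma_y,P_s]P_sf+P_s[\Gamma_y,P_s]f$ and \eqref{commL1} give
\[
\|[\Gamma_y,P_{2s}]f\|_1\le\|[\Gamma_y,P_s]f\|_1+Cs^{\beta/2}L_s .
\]
As $f$ is Lipschitz, $\|[\Gamma_y,P_s]f\|_1\to0$ when $s\to0$. Summing over $s=2^{-i}t$, we get $\|[\Gamma_y,P_t]f\|_1\le Ct^{\beta/4}$.

For the second term, let $\gamma$ be a ray from $y$ with shadow $\gamma'$, and let $k=(P'_\sigma g)\circ\gamma'$. Then $|f\circ\gamma-k|\le Ct$, and Lemma \ref{comm} on $\gamma'$ gives
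\[
\int_0^1|\tau\dot k-b\circ\gamma|\,d\tau\le C\sqrt\sigma L_\sigma+Ct/\sqrt\sigma\le Ct^{\beta/5}.
\]
Let $\varphi=P_t\psi$ with $|\psi|\le1$. The function $(\varphi\circ\gamma)\tau A_\gamma$ is bounded and has total variation at most $Ct^{-1/2}$. Hence its integral against the derivative of $f\circ\gamma-k$ is at most $Ct^{1/2}$ in absolute value. Integrating over $\gamma$, we obtain $|\int\varphi(\Gamma_yf-b)\,dm|\le Ct^{\beta/5}$. Thus $\|P_t(\Gamma_yf-b)\|_1\le Ct^{\beta/5}$.

Finally, $|b(x)-b(z)|\le C\sigma^{-1/2}(d(x,z)+\e)^\beta$, so $|P_tb-b|\le C\sigma^{-1/2}t^{\beta/2}=Ct^{\beta/4}$.
\end{proof}

\begin{proposition}\label{slope}
Let $G,\Lambda$ be as in Proposition \ref{span}, and let $F$ be as in Lemma \ref{pull}. Then for every $q\in M$,
\[
\int_G(\Gamma_qF-r_q)_+\,dm\le C\Lambda T^{\beta/320}.
\]
\end{proposition}

\begin{proof}
Take $a$ and $X$ from Proposition \ref{span}, and put
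\[
e_1=\int|\Gamma_yF-b_y[g]|\,d\nu(y),\qquad e_2=\iint|b_y[\rho_w']-\ip{\nabla\rho_y}{\nabla\rho_w}|\,d\nu(y)\,d\nu(w).
\]
Fix $x$. Apply the Cauchy--Schwarz inequality, with weight $p'_\sigma(\Phi x,\cdot)$, to the vector fields $\int a(x,y)\nabla\rho'_y\,d\nu(y)$ and $\nabla g$ on $M'$. Since $|\nabla g|\le1$, we get at almost every $x$
\[
\Big(\int a(x,y)b_y[g]\,d\nu\Big)^2\le\iint a(x,y)a(x,w)\,b_y[\rho'_w]\,d\nu\,d\nu\le|\nabla\rho_q-X|^2+\Lambda^2e_2 .
\]
As $|\nabla\rho_q|=r_q$, it follows that
\[
\Gamma_qF=\ip X{\nabla F}+\int a(x,y)\Gamma_yF\,d\nu\le r_q+Ct^{-1/2}|X|+\Lambda e_1+\Lambda\sqrt{e_2}.
\]
By Proposition \ref{span} and Lemmas \ref{pull} and \ref{angles}, the integrals over $G$ of the last three terms are at most $C\Lambda t^{1/2}$, $C\Lambda t^{\beta/5}$ and $C\Lambda t^{\beta/20}$.
\end{proof}

\section{Global estimates}\label{global}

\begin{proof}[Proof of Theorem \ref{map}]
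We may assume that $\e$ is small. Fix distinct points $q,x_*\in M$. We estimate $d'(\Phi q,\Phi x_*)$, first for $M,M'\in\M$.

There is a Borel map of $M$ onto a finite subset that moves points by at most $\e$, maps $U$ into $U$, and fixes $q$ and $x_*$. Composing $\Phi$ with it replaces $\e$ by $3\e$, so we may assume that $\Phi$ is Borel. Put
\[
C_5=(n+2)C_1,\qquad\kappa=\frac\beta{320(2n+C_5+2)} .
\]
Apply Lemma \ref{scale} with $T_0^{2^l}=\e^\beta$. The resulting $T$ satisfies \eqref{scales}. Let $\delta=T^\kappa$, which is small, and $\lambda=C_5\log(1/\delta)$. Then $\Lambda\le C\delta^{-C_5-1}$. Let $F$ be given by Lemma \ref{pull} for $g=d'(\Phi q,\cdot)$. By Proposition \ref{slope} and the choice of $\kappa$,
\[
W:=1_G\,(\Gamma_qF-r_q)_+\qquad\text{satisfies}\qquad\|W\|_1\le C\delta^{2n+1}.
\]

We now choose a geodesic along which $W$ is small. By \eqref{MCP} and \eqref{conc},
\[
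H_{T^2}(\gamma_{q,x}(1/2))\le E(T^2)+(n+1)C_1\log(1/\delta)
\]
for all $x$ outside a set of measure $C\delta^{n+1}$. For these $x$, \eqref{osc} shows that $\gamma_{q,x}([\delta,1-\delta])\subset G$. By \eqref{MCP} again,
\[
\int_M\int_\delta^{1-\delta}W(\gamma_{q,x}(\tau))\frac{d\tau}\tau\,dm(x)\le C\delta^{-n}\|W\|_1\le C\delta^{n+1}.
\]
Since $m(B(x_*,\delta))\ge c\delta^n$, there is $x\in B(x_*,\delta)$ such that $\gamma=\gamma_{q,x}$ maps $[\delta,1-\delta]$ into $G$ and the inner integral is at most $C\delta$. On this interval,
\[
\frac d{d\tau}F(\gamma(\tau))=\frac{\Gamma_qF}\tau\le d(q,x)+\frac W\tau .
\]
Therefore $F(\gamma(1-\delta))-F(\gamma(\delta))\le d(q,x_*)+C\delta$. We have $|F-g\circ\Phi|\le C\delta$, and the points $\gamma(\delta)$, $\gamma(1-\delta)$ are within $C\delta$ of $q$, $x_*$. As $\e\le\delta$, Proposition \ref{shadow}(1) gives
\[
d'(\Phi q,\Phi x_*)=g(\Phi x_*)-g(\Phi q)\le d(q,x_*)+C\delta^\beta .
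\]
Here $\delta^\beta\le T_0^{\kappa\beta}=\e^\alpha$ with $\alpha=2^{-l}\kappa\beta^2$.

If $M,M'$ are limit spaces, choose $M_1,M_1'\in\M$ and maps $\phi:M_1\to M$, $\phi':M'\to M_1'$ that change distances by at most $\e$, with $q,x_*,y_0$ in the image of $\phi$. Then $\phi'\circ\Phi\circ\phi$ satisfies \eqref{hyp} with error $3\e$ on a ball of radius $R/2$, and the smooth case applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\e$ be small. Write $x\sim x'$ if $|d(x,y_j)-d'(x',y_j')|\le2\e$ for all $j$. By (a1) and (a2), every point of either space is related to a point of the other, and $x_i\sim x_i'$. Let $\Phi$ be any map with $x\sim\Phi x$ for all $x$. If $y\in U$ and $d(y,y_j)\le\e$, then $d'(\Phi y,y_j')\le3\e$. Hence $\Phi$ satisfies \eqref{hyp} with error $6\e$.

Suppose that $x\sim x'$ and $z\sim z'$. If $x\ne z$, we can take $\Phi x=x'$ and $\Phi z=z'$, and Theorem \ref{map} gives $d'(x',z')\le d(x,z)+C\e^\alpha$. For $x=z$ the same follows by passing through a nearby third point. Exchanging $M$ and $M'$, we obtain
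\[
|d(x,z)-d'(x',z')|\le C\e^\alpha\qquad\text{whenever }x\sim x',\ z\sim z'.
\]
This proves the estimates for the distances and for $d_{GH}$. If $x$ and $i$ are as in (a2), then both $x$ and $x_i$ are related to $x_i'$, so $d(x,x_i)\le C\e^\alpha$. The same holds in $M'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
Choose $n,D,R$ so that $M,M'\in\Mbar$ and $V,V'$ contain balls of radius $R$. Write $x\sim x'$ if $d(x,y)=d'(x',\phi y)$ for all $y\in V$. The points $y\in V$ and $\phi y$ are related only to each other. Hence every selection of $\sim$, in either direction, satisfies \eqref{hyp} for all $\e>0$. By the preceding argument $\sim$ preserves distances, so it is the graph of an isometry extending $\phi$.
\end{proof}

\section{Stability for the noisy heat kernel}\label{heatsec}

\begin{proof}[Proof of Theorem \ref{heat}]
We first check that Varadhan's formula holds uniformly in $\M$:
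\begin{equation}\label{varadhan}
|4t\log p_t(x,y)+d(x,y)^2|\le CtL_t .
\end{equation}
The lower bound for $p_t$ follows from Lemma \ref{lower}, as $H_{t/2}\ge0$. For the upper bound, put $s=t+2t^2$ and $Q=B(x,t)$. The Li--Yau Harnack inequality \cite{LY}, used in each variable, gives $p_t(x,y)\le Cp_s(\tilde x,\tilde y)$ for $\tilde x\in Q$ and $\tilde y\in B(y,t)$. Thus $P_s1_Q\ge c\,m(Q)p_t(x,y)$ on $B(y,t)$. By \eqref{DG} and \eqref{BG},
\[
p_t(x,y)\le Ct^{-n}e^{-(d(x,y)-2t)_+^2/4s}\le Ct^{-n}e^{-d(x,y)^2/4t}.
\]
This proves \eqref{varadhan}.

We may assume that $\sigma$ is small. From \eqref{noise} and \eqref{varadhan} we get $|d(y_j,z_i)^2-d'(y_j',z_i')^2|\le C\sigma^{2/3}$, and hence $|d(y_j,z_i)-d'(y_j',z_i')|\le C\sigma^{1/3}$. The points $z_i$ and $y_k$ together form an $h$-net for $M$, and likewise in $M'$. The matrix of their distances to the points $y_j$ is therefore distance data with error $C\sigma^{1/3}$ of both manifolds. Theorem \ref{main} gives the claim.
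\end{proof}

\appendix
\section{Auxiliary lemmas}

\begin{lemma}\label{jac}
The densities in \eqref{polar} satisfy $A_\gamma\le C$ and $\operatorname{Var}(\tau A_\gamma)\le C$.
\end{lemma}

\begin{proof}
The function $A=A_\gamma$ is a multiple of the polar volume element along $\gamma$. With $k=\dim M$ and $\eta=\sqrt{n-1}\,D$, the Ricci bound says that $j=A^{1/(k-1)}$ satisfies $\ddot j\le\eta^2j$ on $(0,1)$, see \cite{Cha}. Let $j$ attain its maximum at $\tau_0$. If $\tau_0\le1/2$, the maximum principle gives $j(\tau)\ge j(\tau_0)\sinh(\eta(1-\tau))/\sinh\eta$ on $[\tau_0,1]$. The case $\tau_0\ge1/2$ is symmetric. So $A\ge c\max A$ on an interval of length $1/4$, and $\int_0^1A=1$ gives $A\le C$. By \eqref{lap}, $\frac d{d\tau}(\tau A)=A\,\Delta\rho_y\le C$. Since $\tau A$ is non-negative and vanishes at $0$, its total variation is at most $2C$.
\end{proof}

\begin{lemma}\label{ratio}
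If $\chi\ge0$ is continuous and not identically zero, then $\int\chi/P_T\chi\,dm\le C$.
\end{lemma}

\begin{proof}
By \eqref{BG}, $M$ is covered by balls $B_i$ of radius $\sqrt T$ with $\sum_im(B_i)\le C$. By \eqref{gauss}, $P_T\chi\ge c\,m(B_i)^{-1}\int_{B_i}\chi\,dm$ on $B_i$. Hence $\int_{B_i}\chi/P_T\chi\,dm\le Cm(B_i)$.
\end{proof}

\end{document}
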